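\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ThmA}{Theorem}
\newtheorem*{CorA}{Corollary}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\pc}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[A length--area proof of combinatorial rigidity]{A length--area proof of combinatorial rigidity for unicritical polynomials with a priori bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that combinatorially equivalent infinitely renormalizable unicritical polynomials with \textit{a priori} bounds are conformally conjugate. This contains the rigidity theorems of Lyubich and Cheraghi and removes their secondary limbs condition. The proof uses neither the geometry of puzzle pieces nor the pullback argument.
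\end{abstract}

\maketitle

\section{Introduction}

Let $\M_d$ be the set of parameters $c$ for which $P_c(z)=z^d+c$ has a connected Julia set. Two such polynomials are \textit{combinatorially equivalent} if their external rays with rational angles land together in the same pattern. The \textit{rigidity conjecture} predicts that a polynomial $P_c$ with all cycles repelling is the only member of its class. It is a reformulation of the local connectivity of $\M_d$; see \cite{DH1,Sc1}.

For maps that are at most finitely renormalizable, the conjecture was proved by Yoccoz when $d=2$ (see \cite{H}), and by Avila, Kahn, Lyubich and Shen \cite{AKLS} in every degree. The infinitely renormalizable case is usually approached in two steps. The first is to establish \textit{a priori} bounds, which has been done for many combinatorial classes \cite{Ly,K,KL2,KL3,DL,KKL}. The second, our subject, is to deduce rigidity from the bounds.

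The second step was taken by Lyubich \cite{Ly} for $d=2$ and by Cheraghi \cite{Ch} for all $d$. Both assume the \textit{secondary limbs condition} $\mathcal{SL}$, which confines the straightened renormalizations to finitely many truncated secondary limbs. Kahn, Kapiamba and Lyubich \cite[Theorem B]{KKL} recently observed that, for quadratic maps of primitive type, Lyubich's argument works under the weaker hypothesis of bounded puzzle Teichm\"uller diameter. Our proof needs no such hypothesis.

\begin{ThmA}[Rigidity]
Let $f$ and $\tilde f$ be infinitely renormalizable unicritical polynomial-like mappings of degree $d\geq2$ with a priori bounds. If they are combinatorially equivalent, then they are hybrid equivalent. If they are moreover polynomials, then they are conformally conjugate.
\end{ThmA}

With $\mathcal{SL}$ added, this is Theorem 4.1 of \cite{Ch}, the precise form of the main theorem of that paper. As there and in \cite{Ly}, the bounds are assumed for both maps.

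\begin{CorA}
If every polynomial in the combinatorial class of an infinitely renormalizable $P_c$ has a priori bounds, then the class consists of $P_c$ alone, and $\M_d$ is locally connected at $c$.
\end{CorA}

The earlier proofs build a quasi-conformal (q.c.) map level by level. On each level they need to bound the Teichm\"uller distance between puzzle pieces. In \cite{Ly} this comes from the geometry of the principal nest, and in \cite{Ch} from \cite{AKLS}, which rests on the Covering Lemma \cite{KL1}. The maps of all levels are then glued in the correct homotopy class, and the pullback argument is applied to the result.

We construct no q.c.\ map, and we work on one level at a time. Let $h$ be the topological conjugacy, which is conformal off the Julia set. We estimate how often the $h$-image of a horizontal segment crosses a vertical line. The univalent copies of a little Julia set have bounded distortion, and $h$ sends copies to copies. A line that meets a copy twice can be rerouted through that copy, skipping everything in between. After the lines of both planes have been rerouted, the crossings are controlled by area, and so $h$ is q.c. A little Julia set may be close to a segment, so we first attach hairs to it, to make sure that lines do meet it twice. Besides classical analysis, the proof uses only the compactness of polynomial-like mappings and the standard combinatorics of renormalization.

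Several ideas have earlier sources. Letting curves pass through continua is the idea of Schramm's transboundary extremal length \cite{Schr}. Our criterion for quasi-conformality is in the tradition of Heinonen and Koskela \cite{HK}, whose theorem and its variants were applied to rigidity in \cite{PR,Sm,KSvS}. The closest criterion we know is that of Ntalampekos \cite{N}. It requires sets of bounded eccentricity in both planes, whereas ours may have arbitrarily small area. Propositions \ref{unbranched} and \ref{top} and the last step of the proof adapt results of Lyubich \cite[\S9]{Ly}, Jiang \cite{Ji} and McMullen \cite[Chapter 10]{Mc}, respectively. We include their proofs.

Section 2 collects the background. Section 3 contains the two new tools, Lemma \ref{gate} and Proposition \ref{criterion}. The theorem is proved in Section 4, and the two preparatory propositions in the Appendix.

\section{Polynomials and renormalization}

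We write $|E|$ for the Lebesgue measure of a set in the line or in the plane. If $B$ is a round disk or a square, $\lambda B$ is the concentric one that is $\lambda$ times as large.

\subsection{Polynomial-like mappings}
A \textit{polynomial-like mapping} is a proper holomorphic map $g:V\to U$ of degree $D\ge2$ between topological disks $V\Subset U$. Its filled Julia set $K(g)$ will always be connected. We say that $g$ has \textit{modulus at least} $\eps$ if an annulus of modulus $\eps$ in $U$ surrounds $V$. The sets $U^s:=g^{-s}(U)$ are disks shrinking to $K(g)$, and $g:U^{s+1}\to U^s$ has modulus at least $\eps/D^s$.

Along with Koebe's theorem we use the following standard facts. Here $E$ is a connected subset of a topological disk $U$.
\begin{itemize}
\item[(K1)] If $E$ has hyperbolic diameter at most $R$ in $U$ and $z\notin U$, then $|z-w|\le C(R)|z-w'|$ for all $w,w'\in E$. Hence $\diam E\le 2C(R)\dist(E,\partial U)$.
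\item[(K2)] If an annulus of modulus $\eps$ in $U$ surrounds $E$, then the hyperbolic diameter of $E$ is bounded in terms of $\eps$.
\item[(K3)] Under a proper holomorphic map of degree $D$ between disks, each component of the preimage of a hyperbolic disk of radius $R$ has hyperbolic diameter bounded in terms of $R$ and $D$.
\end{itemize}

The next statement is \cite[Theorem 5.8]{Mc}, with the limit restricted to smaller domains, together with the usual semicontinuity of Julia sets.

\begin{thm}[Compactness]\label{compact}
Let $g_k:V_k\to U_k$ be polynomial-like of degree $D$ and modulus at least $\eps$, with $0\in K(g_k)$ and $\diam K(g_k)=1$. Along a subsequence, $g_k$ converges uniformly on $\overline V$ to a polynomial-like mapping $g:V\to U$ of degree $D$, where $U$ is bounded and $\overline U\subset V_k$. Every Hausdorff limit of the sets $K(g_k)$ lies between $\partial K(g)$ and $K(g)$.
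\end{thm}

\subsection{Combinatorics of a map}
Let $f=P_c$ be infinitely renormalizable, with Julia set $J$, and let $\pc$ be the closure of $\{f^k(0):k\ge0\}$. All cycles of $f$ are repelling and the orbit of $0$ is infinite. The set $J$ equals the filled Julia set, so it is nowhere dense and has connected complement. For large $R$ the compact sets $\{|f^k|\le R\}$ decrease to $J$. Therefore
\begin{equation}\label{shrink}
\text{the radius of a round disk on which $|f^k|\le R$ tends to $0$ as $k\to\infty$.}
\end{equation}

Let $p_1<p_2<\cdots$ be the periods of the successive (simple) renormalizations. The $n$-th renormalization is a polynomial-like restriction $g_n=f^{p_n}:V_n\to U_n$ of degree $d$, with filled Julia set $K_n\ni0$. The map $f$ has \textit{a priori bounds} if all the $g_n$ can be chosen with modulus at least some $\eps>0$. The sets $f^i(K_n)$, $0\le i<p_n$, are the \textit{little Julia sets of level $n$}. We recall their basic properties; see \cite{Mc,Mi} for $d=2$ and \cite{Sc2} for all $d$.
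\begin{itemize}
\item[(R1)] The set $K_n$ does not depend on the choice of $V_n$ and $U_n$. The $p_n$ little Julia sets of level $n$ are distinct and cover $\pc$.
\item[(R2)] A little Julia set of level $n+1$ lies in one little Julia set of level $n$ and is disjoint from the others. Either the sets of level $n+1$ are pairwise disjoint (the level is \textit{primitive}), or those in $K_n$ have a common point (it is \textit{satellite}).
\item[(R3)] Each point of $J\setminus K_n$ is separated from $0$ by two rational rays with a common landing point.
\end{itemize}
Infinitely renormalizable polynomials are combinatorially equivalent exactly when they lie in the same nest of copies of $\M_d$, which is the definition used in \cite{Ch}. They then have the same periods and the same primitive levels. Polynomial-like mappings are combinatorially equivalent if they have combinatorially equivalent straightenings.

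\subsection{Good levels}
The renormalization $g_n:V_n\to U_n$ is \textit{unbranched} if $\pc\cap U_n\subset K_n$. Let $\N$ be the set of primitive levels if this set is infinite, and the set of all sufficiently large levels otherwise.

\begin{prop}\label{unbranched}
If $f$ has a priori bounds, then the renormalizations $g_n$, $n\in\N$, can be chosen unbranched and with moduli bounded away from zero.
\end{prop}

This is proved in the Appendix. Rescale these maps and apply Theorem \ref{compact}. Use the range of the limit as the range of the rescaled maps, and follow a repelling periodic point of the limit. After replacing $\N$ by an infinite subset, we obtain constants $\eps$, $C$ and $j$ such that for all $n\in\N$:
\begin{itemize}
\item[(G1)] $g_n$ is unbranched, its modulus is at least $\eps$, and $\diam U_n\le C\diam K_n$;
\item[(G2)] $g_n^j$ has a fixed point in $K_n$ whose multiplier has absolute value at least $8$.
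\end{itemize}
The integer $j$ may be replaced by any multiple.

A \textit{branch} on a disk $U$ is a univalent map $\phi:U\to\cc$ with $f^k\circ\phi=\mathrm{id}$ for some $k\ge0$. By (G1), $V_n$ has bounded hyperbolic diameter in $U_n$ and contains a hyperbolic disk of definite radius, and the hyperbolic diameter of $K_n$ is bounded below. So for a branch $\phi$ on $U_n$, the set $\phi(V_n)$ contains a round disk of radius comparable to its diameter. The iterate $f^{k+p_n}$ maps this disk into $U_n$. By Koebe's theorem and \eqref{shrink},
\begin{equation}\label{small}
\diam\phi(V_n)\le C\diam\phi(K_n)\longrightarrow0\quad\text{as $n\to\infty$ in $\N$, uniformly in $\phi$.}
\end{equation}

\begin{lem}\label{pull}
Let $g=f^p:V\to U$ be an unbranched renormalization, and let $Y\subset U$ satisfy $g^{-1}(Y)\subset Y$. Suppose that $Z\subset\cc$ is connected and that $k\ge0$ is the least integer with $f^k(Z)\subset Y$. Then a branch of $f^{-k}$ on $U$ maps $f^k(Z)$ onto $Z$.
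\end{lem}

\begin{proof}
Otherwise, for some $1\le m\le k$, the component of $f^{-m}(U)$ containing $f^{k-m}(Z)$ contains $0$. Then $f^m(0)\in\pc\cap U\subset K(g)$, so $p$ divides $m$ by (R2). The component is therefore $U^{m/p}$, and $f^{k-m}(Z)\subset g^{-m/p}(Y)\subset Y$. This contradicts the choice of $k$.
\end{proof}

\section{Thick continua}

\subsection{Gates}
A \textit{gate} of a continuum $X$ is a closed square $Q$, with sides parallel to the axes, such that every horizontal line meeting $Q$ meets $X$ both to the left and to the right of $Q$. We call $X$ \textit{$M$-thick} if every rotated copy of $X$ has a gate of side $(\diam X)/M>0$. The \textit{height} of a point is its imaginary part. Gates will come from the following observation.
\begin{itemize}
\item[($*$)] If two subcontinua of $X$, at distance at least $3w$, each meet both boundary lines of a horizontal strip of width $w$, then $X$ has a gate of side $w$.
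\end{itemize}
Indeed, each of them contains a continuum that crosses the strip and lies in it. The projections of these two continua to the real axis are intervals more than $2w$ apart, and a gate fits between them.

\begin{lem}\label{gate}
For all $D\ge2$ and $\eps>0$ there are $N$ and $\delta>0$ with the following property. Let $G:V\to U$ be polynomial-like of degree $D$ and modulus at least $\eps$, and let $\gamma\subset U$ be an arc from $K(G)$ to $\partial V$. Then $K(G)\cup\bigcup_{s=0}^N G^{-s}(\gamma)$ has a gate of side $\delta\diam K(G)$.
\end{lem}

\begin{proof}
Suppose that $G_k$ and $\gamma_k$ violate the statement with $N=k$ and $\delta=1/k$, and let $X_k$ be the corresponding continua. Normalize as in Theorem \ref{compact} by translations and dilations. Let $G:V\to U$ be a limit, and put $K=K(G)$. We will find gates of a fixed size for infinitely many $X_k$, which is a contradiction.

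Fix a compact neighborhood $H\subset V$ of $K$. Replace $\gamma_k$ by a subarc in $H$ that starts at a point $a_k\in\partial H$ and ends on $K(G_k)$. We may assume that $a_k\to a$. Since $a\in U\setminus K$, the sets $G^{-s}(a)$ converge to $\partial K$ as $s\to\infty$. Each inverse branch of $G^s$ near $a$ is a limit of inverse branches of $G_k^s$.

\smallskip
\textit{Case 1: $K$ does not lie in a horizontal line.} Stop $\gamma_k$ when it first leaves a small fixed disk about $a$. Along a subsequence, these initial arcs converge to a nondegenerate continuum $\alpha\ni a$. Call the components of the sets $G^{-s}(\alpha)$ \textit{lifts}. They are disjoint from $K$, and they are limits of subcontinua of $X_k$. By (K1), there are arbitrarily small lifts near every point of $\partial K$.

Choose a repelling periodic point $z_0$, of period $m$, whose height is interior to the interval of heights of $K$. Let $B$ be a small round disk about $z_0$, and let $\chi:B\to B$ be the branch of $G^{-m}$ fixing $z_0$. It suffices to find a lift in $B$ that is not a horizontal segment. Indeed, such a lift and $K$ are disjoint and cross a common strip, so ($*$) applies to their approximations in $X_k$.

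Suppose that all lifts in $B$ are horizontal segments. Since $\chi$ maps lifts to lifts, $\Im\chi'$ vanishes on each of them, and hence on the whole horizontal chord of $B$ containing it. If infinitely many such chords accumulated at $z_0$, then $\Im\chi'$ would vanish identically and $G^m$ would be affine. So all lifts near $z_0$ lie on the horizontal line through $z_0$, and the same then holds for $\partial K$ near $z_0$. Being connected, $\partial K$ contains a segment of this line. The lifts near the midpoint of this segment lie in $K$, which is absurd.

\smallskip
\textit{Case 2: $K$ is a real segment of length $1$.} Fix $s$ so large that three points of $G^{-s}(a)$ have real parts in $K$. They are not real, so two of them lie on the same side of the real axis, say at heights greater than $2\tau>0$. Let $\gamma_k'$ and $\gamma_k''$ be the lifts of $\gamma_k$ under $G_k^s$ that start near these two points. They end on $K(G_k)$. Stop each of them when it first reaches height $\tau$. If the stopped arcs stay a definite distance apart, ($*$) gives the gates.

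Otherwise, after passing to a subsequence and possibly exchanging the lifts, there are parameters $t_k\le u_k$ on the stopped arcs such that $\gamma_k'(t_k)$ and $\gamma_k''(u_k)$ tend to the same point $w$. The arc $\gamma_k''[0,u_k]$ lies in $\{\Im z\ge\tau\}$, and $G^{-s}(K)=K$. Hence $\gamma_k[t_k,u_k]$ stays at distance greater than some fixed $2\sigma>0$ from $K$. Close up this arc by a segment, which shrinks to $G^s(w)$, to get a loop $\ell_k$.

Since $G^s$ is locally injective at $w$, the lift of $\ell_k$ that starts at $\gamma_k''(t_k)$ ends at $\gamma_k'(t_k)$. These two points are distinct, so $\ell_k$ winds around $K(G_k)$, and hence around $K$. Fix a closed horizontal strip of width at most $1/3$ that lies in $\{|\Im z|<\sigma\}$ and misses $G^s(w)$. The loop avoids the rectangle $K\times[-\sigma,\sigma]$, so it crosses the strip both to the left and to the right of this rectangle. For large $k$ the two crossings are subarcs of $\gamma_k$, and ($*$) applies.
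\end{proof}

\subsection{Rerouting lines}
Let $L_t=\{\Im z=t\}$. A \textit{chord} of $X$ on $L_t$ is an open interval of $L_t$ with both endpoints in $X$.

\begin{lem}\label{reroute}
Let $X_1,\dots,X_m$ be $M$-thick continua, $M\ge1$, with diameters $r_i$. Suppose that points $x_i\in X_i$ satisfy $|x_i-x_l|\ge\min(r_i,r_l)/M$ for $i\ne l$. Let $B_i$ be the closed disk of radius $2Mr_i$ about $x_i$, and let $\Omega=\bigcup B_i$. Then on each line $L_t$ one can choose finitely many disjoint chords of the $X_i$ so that, if $A_t$ is what remains of $L_t$ after their removal, the sets $E_i:=\{t:A_t\cap B_i\neq\emptyset\}$ satisfy
\[\sum_i|E_i|^2\le C(M)\,|\Omega|.\]
\end{lem}

\begin{proof}
Number the continua so that $r_1\ge r_2\ge\cdots$, and let $Q_i$ be a gate of $X_i$ of side $r_i/M$. The separation of the $x_i$ implies that
\begin{equation}\label{count}
\#\{i:\ r/2<r_i\le r,\ |x_i-z|\le r_i\}\le C\qquad\text{for all $z\in\cc$ and $r>0$.}
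\end{equation}

If $L_t$ meets $Q_i$, let $c_i(t)$ be the longest chord of $X_i$ on $L_t$. It contains $Q_i\cap L_t$ and lies within distance $r_i$ of $x_i$. Go through these chords in order, and choose each one that is disjoint from those already chosen. The endpoints of $c_i(t)$ are semicontinuous in $t$, so the sets below are measurable.

Let $F_i=\{t:A_t\cap Q_i\ne\emptyset\}$. If $t\in F_i$, then $c_i(t)$ was rejected, but it lies in no chosen chord. So it contains an endpoint of a chosen chord $c_l(t)$ with $l<i$. Summing \eqref{count} over dyadic scales at these endpoints, we get
\[\sum_{i:\,t\in F_i}r_i\le C\sum_{c_l(t)\text{ chosen}}r_l\le C\,|L_t\cap\Omega|.\]
Integration in $t$ gives
\begin{equation}\label{conflict}
\sum_i r_i|F_i|\le C|\Omega|.
\end{equation}

The \textit{parent} of $i$ is the largest $l$ with $B_i\subset Q_l$, if there is one. Necessarily $l<i$. Call two indices \textit{siblings} if they have the same parent or if both have none. If $i<i'$ are siblings, then $B_{i'}\not\subset Q_i$. If in addition $\frac12Q_i$ meets $\frac12Q_{i'}$, this forces $r_{i'}\ge r_i/(16M^2)$. By \eqref{count}, the squares $\frac12Q_i$ in any family of siblings have bounded overlap.

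The indices without a parent thus contribute at most $\sum(4Mr_i)^2\le C|\Omega|$. If $i$ has parent $l$, then $E_i\subset F_l$. Let $m_l$ be the uncentered Hardy--Littlewood maximal function of the indicator of $F_l$. The heights of $B_i$ form an interval of length $4Mr_i$, so $|E_i|\le4Mr_i\,m_l(\Im z)$ for all $z\in Q_i$. By the bounded overlap and the maximal theorem in $L^2$,
\[\sum_{i\text{ with parent }l}|E_i|^2\le C\int_{Q_l}m_l(y)^2\,dx\,dy\le Cr_l|F_l|.\]
Sum over $l$ and use \eqref{conflict}.
\end{proof}

\subsection{A criterion for quasi-conformality}

\begin{prop}\label{criterion}
Let $h$ be an orientation preserving homeomorphism of $\cc$ that is conformal outside a compact set $J$. Suppose that there is $M\ge1$ such that for every $\eta>0$ one can find a set $\Lambda$, continua $X_1,X_2,\dots$, and points $x_i\in X_i$ with these properties:
\begin{itemize}
\item[(a)] $\diam X_i<\eta$, and the interiors of the $X_i$ cover $J\setminus\Lambda$;
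\item[(b)] $X_i$ and $h(X_i)$ are $M$-thick;
\item[(c)] $\diam X_l\le M\dist(x_i,X_l)$ and $\diam h(X_l)\le M\dist(h(x_i),h(X_l))$ for $i<l$;
\item[(d)] $\Lambda$ has finite covers by open sets $O$ with $\sum\diam O\,\diam h(O)$ arbitrarily small.
\end{itemize}
Then $h$ is quasi-conformal.
\end{prop}

\begin{proof}
Let $u=\Re h$, and let $R=[a,b]\times I$ be a closed rectangle. We first show that
\begin{equation}\label{main}
\int_I|u(b+it)-u(a+it)|\,dt\le C(M)\sqrt{|R|\,|h(R)|}.
\end{equation}
Fix $\eta$. Cover $\Lambda$ as in (d) with sum less than $\eta$, and cover the rest of $J$ by finitely many $X_i$. Of these, keep only the ones that meet $R$. Let $\omega$ be the supremum of $|h(z)-h(z')|$ over points with $|z-z'|\le\eta$ in the $\eta$-neighborhood of $R$. Then $\omega\to0$ as $\eta\to0$.

By (b) and (c), Lemma \ref{reroute} applies to the $X_i$ and the horizontal lines $L_t$. After a quarter turn, it also applies to the $h(X_i)$ and the vertical lines $\tilde L_s=\{\Re z=s\}$. We mark the objects from the second application with a tilde.

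Let $\Gamma_t$ be the union of $A_t\cap R$ with those $X_i$ whose chosen chord on $L_t$ meets $R$. For $t\in I$, this is a continuum that comes within $\eta$ of $a+it$ and of $b+it$. Let $\tilde\Gamma_s$ be the union of $\tilde A_s$ with those $h(X_i)$ that have a chosen chord on $\tilde L_s$. This set is closed and connected, lies within $\omega$ of $\tilde L_s$, and agrees with $\tilde L_s$ near infinity. Suppose that $s$ lies between $u(a+it)$ and $u(b+it)$, at distance more than $2\omega$ from both. Then $h(\Gamma_t)$ must meet $\tilde\Gamma_s$, at some point $h(z)$. We bound the area of the set of such pairs $(t,s)$.

Suppose first that $z$ lies in none of the $X_i$. Then $(t,s)=(\Im z,u(z))$, and $z$ lies in $R\setminus J$ or in one of the sets $O$. Off $J$, the map $z\mapsto(\Im z,u(z))$ has Jacobian at most $|h'|$ in absolute value. So these pairs fill an area of at most
\[\int_{R\setminus J}|h'|+\sum\diam O\,\diam h(O)\le\sqrt{|R|\,|h(R)|}+\eta.\]

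Otherwise, let $i$ be the least index with $z\in X_i$. Either $z\in A_t$, or $z$ lies in some $X_l$, $l\ge i$, with a chosen chord on $L_t$. In the latter case $r_l\le Mr_i$ by (c), so the endpoints of that chord lie in $A_t\cap B_i$. In both cases $t\in E_i$. In the same way, $s\in\tilde E_i$. These pairs fill an area of at most
\[\sum|E_i|\,|\tilde E_i|\le C\sqrt{|\Omega|\,|\tilde\Omega|}.\]

Thus the left side of \eqref{main} is at most
\[4\omega|I|+\eta+\sqrt{|R|\,|h(R)|}+C\sqrt{|\Omega|\,|\tilde\Omega|}.\]
The sets $\Omega$ and $\tilde\Omega$ lie within $C\eta$ of $R$ and within $C\omega$ of $h(R)$, respectively. Letting $\eta\to0$ proves \eqref{main}.

The hypotheses are invariant under rotations of either plane, so \eqref{main} also holds for $\Im h$, and for the vertical direction. Let $h_r(z)$ be the average of $h$ over the square $z+Q$, where $Q=[0,r]^2$. These four inequalities give $|Dh_r(z)|^2\le Cr^{-2}|h(z+Q)|$. By Fubini's theorem, $\int_B|Dh_r|^2\le C|h(B+Q)|$ for every closed disk $B$. Letting $r\to0$, we find that $h\in W^{1,2}_{\mathrm{loc}}$ and $\int_B|Dh|^2\le C|h(B)|$. A planar Sobolev homeomorphism is differentiable almost everywhere \cite{LV}. Shrinking $B$ to a point, we get $|Dh|^2\le C\det Dh$ almost everywhere. This is the analytic definition of quasi-conformality.
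\end{proof}

\section{Proof of the rigidity theorem}

\subsection{Reductions}
A polynomial-like mapping is hybrid equivalent to a polynomial \cite{DH2}, and a q.c.\ conjugacy preserves \textit{a priori} bounds. So we may assume that $f=P_c$ and $\tilde f=P_{\tilde c}$ have the same landing pattern, and we must show that $c=\tilde c$. Objects associated with $\tilde f$ carry a tilde. Since the two maps have the same primitive levels, we can choose $\N$ and $j$ so that (G1) and (G2) hold for both.

Let $h:\cc\setminus J\to\cc\setminus\tilde J$ be the conformal conjugacy that is the identity in the B\"ottcher coordinates. The proof consists of three steps:
\[\text{$h$ extends to a homeomorphism}\ \Longrightarrow\ \text{$h$ is q.c.}\ \Longrightarrow\ \text{$h$ is conformal.}\]
The first step is a routine argument with rays, given in the Appendix.

\begin{prop}\label{top}
The map $h$ extends to a homeomorphism of $\cc$ that conjugates $f$ to $\tilde f$.
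\end{prop}

In particular $h(0)=0$ and $h(\pc)=\tilde\pc$, and $h(K_n)=\tilde K_n$ by (R1).

\subsection{Little Julia sets with hairs}
Fix $n\in\N$ and drop it from the notation, so that $g=f^p:V\to U$ has filled Julia set $K$. In this subsection, all constants are independent of $n$.

Let $G=f^{jp}$ and $U'=U^j$, and put $W=h^{-1}(\tilde U)$ and $W'=h^{-1}(\tilde U')$. Then $G:U'\to U$ and $G:W'\to W$ are polynomial-like with filled Julia set $K$, and both are iterates of unbranched renormalizations. We have no bound on the modulus of the second one, and no information on the relative position of $U$ and $W$.

Let $Y$ be the component of $U'\cap W'$ containing $K$. The component of $f^{-p}(Y)$ containing $K$ lies in $Y$. So Lemma \ref{pull} applies to $Y$ both in $U$ and in $W$.

Let $z_0\in K$ be the fixed point of $G$ given by (G2). Let $\Delta$ be the closed round disk about $z_0$ of radius $r=\dist(z_0,\partial W')$. Since $G$ maps $\Delta$ into $\overline W$, the Schwarz lemma and the Koebe one-quarter theorem give $8r\le4\dist(z_0,\partial W)$. Thus
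\begin{equation}\label{delta}
\Delta\subset\overline{W'},\qquad\Delta\cap\partial W'\ne\emptyset,\qquad\operatorname{int}(2\Delta)\subset W.
\end{equation}
Exchanging the roles of $f$ and $\tilde f$ gives a round disk $\tilde\Delta\subset h(\overline{U'})$, centered on $\tilde K$, that touches $h(\partial U')$. Take $N$ and $\delta$ from Lemma \ref{gate}, for degree $d^j$ and modulus $\eps$, and define
\[X^U=\overline Y\cup\bigcup_{s=0}^NG^{-s}(h^{-1}(\tilde\Delta))\subset\overline{U'},\qquad
X^W=\overline Y\cup\bigcup_{s=0}^NG^{-s}(\Delta)\subset\overline{W'}.\]
The preimages are taken under $G:U'\to U$ in the first formula and under $G:W'\to W$ in the second.

A \textit{pair of time $k$} consists of branches $\phi$ on $U$ and $\psi$ on $W$ of $f^{-k}$ that agree on $Y$. To each pair we associate the continuum
\[X=\phi(X^U)\cup\psi(X^W).\]
The construction is symmetric: $h(X)$ is the continuum associated in the same way with a pair for $\tilde f$. So the next lemma also holds in the plane of $\tilde f$.

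\begin{lem}\label{hairy}
There is $M$, independent of $n$ and of the pair, such that $X$ is $M$-thick and
\[\diam X\le M\dist(z,X)\qquad\text{for all }z\notin\phi(U)\cup\psi(W).\]
Moreover, $\diam X\to0$ as $n\to\infty$, uniformly over all pairs.
\end{lem}

\begin{proof}
Let $\kappa=\diam\phi(K)$ and $\rho=\diam\psi(\Delta)$. By \eqref{small}, $\diam\phi(X^U)\le C\kappa$. Let $E$ be a component of $G^{-s}(\Delta)$ with $1\le s\le N$. It meets $K$. By \eqref{delta} and (K3), it has bounded hyperbolic diameter in a component of $G^{-s}(\operatorname{int}2\Delta)$, and hence in $W'$. Since $\Delta$ joins $K$ to $\partial W'$, (K1) gives
\[\diam\psi(E)\le C\dist(\psi(E),\partial\psi(W'))\le C(\kappa+\rho).\]
Therefore $\diam X\le C(\kappa+\rho)$.

By \eqref{delta} and Koebe's theorem, $\psi(\Delta)$ contains a round disk of radius $\rho/C$. So every rotated copy of $X$ has a gate of side $\rho/C$. Next, the $h$-preimage of a suitable radius of $\tilde\Delta$ is an arc from $K$ to $\partial U'$. Apply Lemma \ref{gate} to the $\phi$-image of this arc and to $\phi\circ G\circ\phi^{-1}$, conjugated by any rotation. It shows that every rotated copy of $X$ has a gate of side $\delta\kappa$. Hence $X$ is $M$-thick.

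The set $X$ is the union of $\phi(X^U)$, $\psi(\Delta)$ and the sets $\psi(E)$. Each of these meets $\phi(K)$ and has bounded hyperbolic diameter in $\phi(U)$ or in $\psi(W)$. If $z$ lies in neither domain, (K1) shows that all points of $X$ are at comparable distances from $z$. This proves the inequality.

Finally, $\kappa\to0$ by \eqref{small}. The iterate $f^{k+jp}$ maps the round disk in $\psi(\Delta)$ into $\overline W$, which is bounded independently of $n$. So $\rho\to0$ by \eqref{shrink}.
\end{proof}

\subsection{Quasi-conformal equivalence}\label{qc}
We verify the hypotheses of Proposition \ref{criterion}. Given $\eta$, take $n\in\N$ so large that all the continua $X$ have diameter less than $\eta$. List the pairs $(\phi_i,\psi_i)$ so that their times $k_i$ are nondecreasing. Let $X_i$ be the associated continua, and let $x_i=\phi_i(0)$. Let $\Lambda=\Lambda_n$ be the set of points of $J$ whose orbits never enter $Y$.

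If $z\in J\setminus\Lambda$, then Lemma \ref{pull}, applied at the first entry of $z$ to $Y$, gives a pair with $z\in\phi_i(Y)$. This proves (a). Property (b) is part of Lemma \ref{hairy}. So is (c), once we know that $x_i\notin\phi_l(U)\cup\psi_l(W)$ for $i<l$. But $f^{k_l}$ is univalent on each of these two domains. If $k_i<k_l$, then $x_i$ is a critical point of $f^{k_l}$. If $k_i=k_l$, then $x_i$ and $x_l$ are distinct points with the same image.

It remains to check (d). Here the constants may depend on $n$. The set $\Lambda$ is compact and forward invariant. It misses $\pc$, because every point of $\pc$ visits $K$. Choose $r>0$ so that the disks $B(w,2r)$, $w\in\Lambda$, miss $\pc$.

For $z\in\Lambda$ and $k\ge0$, put $w=f^k(z)$, and let $\chi$ be the branch of $f^{-k}$ on $B(w,2r)$ with $\chi(w)=z$. By Koebe's theorem, there are a universal $\theta>0$ and a round open disk $B$ about $z$ with
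\[\chi(B(w,\theta r))\subset B\quad\text{and}\quad3B\subset\chi(B(w,r)).\]
By \eqref{shrink}, $B$ is arbitrarily small for large $k$. By the compactness of $\Lambda$, the sets $B(w,\theta r)\setminus J$ and $h(B(w,\theta r))$ contain round disks of definite radius, and $h(B(w,r))$ has bounded hyperbolic diameter in $h(B(w,2r))$. Koebe's theorem for $\chi$ and $h\circ\chi\circ h^{-1}$ now gives
\[(\diam3B)^2\le C|B\setminus J|,\qquad(\diam h(3B))^2\le C|h(B)|.\]
Cover $\Lambda$ by finitely many such disks inside the $t$-neighborhood $J_t$ of $J$. Select disjoint ones whose triples still cover $\Lambda$. Then
\[\sum(\diam3B)^2\le C|J_t\setminus J|,\qquad\sum(\diam h(3B))^2\le C|h(J_t)|.\]
As $t\to0$, the first sum tends to zero and the second stays bounded. This proves (d), by the Cauchy--Schwarz inequality, and it also shows that $|\Lambda_n|=0$. We conclude that $h$ is q.c.

\subsection{Promotion to conformal conjugacy}
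The Beltrami coefficient $\mu$ of $h$ is $f$-invariant and vanishes off $J$. Suppose that $\mu\ne0$ on a set of positive area. Then $\mu$ has a Lebesgue point $z\in J$ with $\mu(z)\ne0$ that lies in none of the sets $\Lambda_n$. By \S\ref{qc}, for each $n\in\N$ there is a branch $\phi_n$ on $U_n$ with $z\in\phi_n(V_n)$.

The polynomial-like mappings $\phi_n\circ g_n\circ\phi_n^{-1}$ preserve $\mu$. Normalize them as in Theorem \ref{compact} by translations and dilations, and let $g$ be a limit. By \eqref{small}, the rescaled coefficients converge locally in measure to the constant $\mu(z)$. So $g$ preserves a nonzero constant Beltrami coefficient. This means that $g'$ is real, and therefore constant, which is impossible for a map of degree $d\ge2$.

Hence $\mu=0$ almost everywhere, and $h$ is conformal on $\cc$. It fixes $0$ and is tangent to the identity at infinity, so $h=\mathrm{id}$ and $c=\tilde c$. The theorem is proved. \qed

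\appendix
\section*{Appendix}

\begin{proof}[Proof of Proposition \ref{unbranched}]
We begin with a claim. Let a polynomial $F$ have two polynomial-like restrictions $V_A\to U_A$ and $V_B\to U_B$, of degree at most $D$ and modulus at least $\eps$, with disjoint filled Julia sets $A$ and $B$. Then $B$ misses $U_A^m$ for some $m$ depending only on $D$ and $\eps$.

Let $r=\min(\diam U_A^2,\diam B)$. By (K1) and (K2), there is $\rho=\rho(D,\eps)>0$ such that the $\rho r$-neighborhoods of $U_A^2$ and $B$ lie in $V_A$ and $V_B$, respectively. Suppose that $x\in B\cap U_A^m$. The points $F^i(x)$, $0\le i\le m-2$, lie in $B\cap U_A^2$, which has diameter at most $r$. Let $O_i$ be the component of $V_A\cap V_B$ containing $F^i(x)$. If $m$ is large, two of the points are closer than $\rho r$, so $O_k=O_l$ for some $k<l$. Now $F$ maps $O_i$ onto a component of $U_A\cap U_B$, so $F(O_i)\supset O_{i+1}$. Hence $V_A\cap V_B$ contains arbitrarily long orbits. It follows that $A$ meets $B$, a contradiction. This proves the claim.

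Each little Julia set of level $n$ is the filled Julia set of a restriction of $f^{p_n}$ that is conformally conjugate to $g_n$ by an iterate of $f$. If level $n$ is primitive, apply the claim with $A=K_n$ and with $B$ any other little Julia set of that level. It gives $\pc\cap U_n^m\subset K_n$, so $g_n:U_n^{m+1}\to U_n^m$ is the required restriction.

Suppose now that level $n+1$ is satellite. We show that $q=p_{n+1}/p_n$ is bounded. Let $A_1,\dots,A_q$ be the little Julia sets of level $n+1$ in $K_n$, and let $\alpha$ be their common point. Each $A_i$ contains a critical point $c_i$ of $F=f^{p_{n+1}}$. These points are distinct, because $0$ is not periodic. The \textit{a priori} bounds give $\rho>0$ such that the $(\rho\diam A_i)$-neighborhood of $A_i$ contains no other critical point of $F$. So for $l\ne i$,
\[\diam A_l\ge|c_l-\alpha|\ge\rho\diam A_i\qquad\text{and}\qquad|c_l-c_i|\ge\rho\diam A_i.\]
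If $R=\max\diam A_i$, the points $c_i$ are thus $\rho^2R$-separated and lie within $R$ of $\alpha$. This bounds $q$.

By (R1) and (R2), $\pc\setminus K_n$ is covered by little Julia sets $B$ of level $n+1$ that are disjoint from $K_n$. Apply the claim to each of them and to $A=K_n$, with the restriction $g_n^q:U_n^q\to U_n$ of bounded degree. It gives $\pc\cap U_n^{qm}\subset K_n$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Proposition \ref{top}]
Exhaust the rational angles by increasing finite sets $\Theta_m$. Cut the region inside the equipotential of potential $1/m$ along the closed rays with angles in $\Theta_m$. Call the closures of the resulting components \textit{pieces of depth $m$}. We show that their diameters tend to zero uniformly in $m$.

If not, some nest of pieces intersects in a nondegenerate continuum $Z\subset J$. For all $k$ and $m$, the set $f^k(Z)$ lies in a single piece of depth $m$. Fix $n\in\N$ so large that the diameters in \eqref{small} are less than $\diam Z$. By (R3), for large $m$ the component $T$ containing $0$ has closure in $V_n$. If $f^k(Z)$ met $T$, it would lie in $V_n$. Lemma \ref{pull}, with $Y=V_n$, would then give $Z\subset\phi(V_n)$ for a branch $\phi$, contrary to the choice of $n$. So the closure $\Lambda$ of the forward orbit of $Z$ misses $T$.

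Every point of $\pc$ visits $T$, because $\diam K_l\to0$. Hence $\Lambda$ misses $\pc$. The complement of $\Lambda$ is connected, since it contains the dense connected set $\cc\setminus J$. So $\Lambda$ is covered by finitely many disjoint open Jordan disks that miss $\pc$. Each $f^k(Z)$ lies in the compact set $\Lambda\cap O$ for one such disk $O$. Pulling $O$ back and using (K1), we obtain round disks of radius at least $(\diam Z)/C$ on which the iterates $f^k$ are uniformly bounded. This contradicts \eqref{shrink}.

The same argument applies to $\tilde f$. Since the landing patterns agree, $h$ induces a bijection between the pieces of depth $m$ of the two maps, under which two pieces meet if and only if their images do. A sequence in $\cc\setminus J$ that converges to $z\in J$ eventually lies in the pieces of depth $m$ containing $z$. The corresponding pieces for $\tilde f$ are small and meet pairwise, so the image sequence converges. Thus $h$ extends continuously to $\cc$, and so does $h^{-1}$. The extensions are mutually inverse conjugacies, because $\cc\setminus J$ and $\cc\setminus\tilde J$ are dense.
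\end{proof}

\end{document}
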